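\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\P{\mathbb P}\def\A{\mathbb A}\def\T{\mathbb T}
\def\CA{\mathcal A}\def\CC{\mathcal C}\def\CD{\mathcal D}\def\CE{\mathcal E}
\def\CL{\mathcal L}\def\CM{\mathcal M}\def\CO{\mathcal O}\def\CR{\mathcal R}
\def\CW{\mathcal W}\def\CY{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Volume of symplectic Fano threefolds]
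{The volume of symplectic Fano threefolds with a pencil of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed symplectic $6$-manifold with $[\omega]=c_1(X)$ that carries an anticanonical Lefschetz pencil modelled on a polarized K3 surface. We prove that $X$ satisfies the Hodge index theorem, so that $b_2(X)\le 20$, and that $c_1(X)^3\le 72$ whenever $b_2(X)\le 16$. No complex structure or group action on $X$ is assumed. Seidel's exact triangle and homological mirror symmetry turn the pencil into a relation among spherical twists on a singular K3 surface with $c_1(X)^3$ triple points. From that relation we construct a variation of Hodge structure over $\P^1$ of degree at most one, and we bound the number of triple points using a modular form of Borcherds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dehn twists and symplectic Fano manifolds}

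Seidel's long exact sequence \cite{Se03}, extended to closed Calabi--Yau manifolds by Oh \cite{Oh}, says that a Dehn twist acts on Floer theory as a spherical twist acts on coherent sheaves. A Lefschetz fibration with Calabi--Yau fibres therefore gives a relation among autoequivalences of the mirror of its fibre. One would like to use such relations to constrain the total space. We do this here for the boundedness problem of symplectic Fano manifolds.

A closed connected symplectic manifold is called \emph{Fano} if $[\omega]=c_1$. In dimension four such a manifold is a del Pezzo surface \cite{OO}, and so $c_1^2\le 9$. In dimension twelve and higher, Fine and Panov \cite{FP10} found non-K\"ahler examples, and their volumes are unbounded. In dimension six it is not known whether there are non-K\"ahler examples, or whether the volume is bounded. The results in the literature that I know of assume a Hamiltonian group action \cite{FP15,LP,KSZ}.

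A smooth complex Fano threefold has $c_1^3\le 64$. When singularities are allowed, the answer is the following theorem, conjectured by Fano and Iskovskikh.

\begin{thm}[Prokhorov \cite{Pr}]
A complex Fano threefold with canonical Gorenstein singularities has $(-K)^3\le 72$.
\end{thm}

The proof uses the minimal model program. We obtain the same number in a symplectic setting, by a different method.

\subsection{K3 pencils}

Lefschetz pencils are understood in the usual symplectic sense: near the base locus and the critical points they have holomorphic models in which $\omega$ is K\"ahler.

\begin{defn}
A \emph{K3 pencil} on a symplectic Fano $6$-manifold $X$ is a Lefschetz pencil with smooth fibre $D$ and base curve $B\subset D$ such that
\begin{enumerate}
\item $D$ is Poincar\'e dual to $c_1(X)$;
\item the pair $(D,B)$ is symplectomorphic to a projective K3 surface with a K\"ahler form and a smooth holomorphic curve dual to that form.
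\end{enumerate}
\end{defn}

A generic anticanonical pencil on a complex Fano threefold with very ample anticanonical class is an example. Condition (2) concerns only one fibre. The vanishing cycles may be arbitrary Lagrangian spheres. Note that $c_1(X)^3=B\cdot B$.

\subsection{Statement of the main result and the issue of singular fibres}

\begin{thm}\label{thm:main}
Let $X$ be a symplectic Fano $6$-manifold with a K3 pencil.
\begin{enumerate}
\item The form $(a,b)\mapsto\int_X a\,b\,c_1(X)$ on $H^2(X;\R)$ has signature $(1,b_2(X)-1)$. In particular $b_2(X)\le 20$.
\item If $b_2(X)\le 16$, then $c_1(X)^3\le 72$.
\end{enumerate}
\end{thm}

Complex Fano threefolds have $b_2\le 10$. The theorem also gives a numerical form of the Kobayashi--Ochiai theorem.

\begin{cor}\label{cor:index}
Suppose $b_2(X)\le 16$ and $c_1(X)=rH$ with $H$ integral and $r>0$. Then $r\le4$. If $r=4$ then $c_1^3=64$, as for $\P^3$. If $r=3$ then $c_1^3=54$, as for the quadric.
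\end{cor}

The result falls short of the full boundedness problem. The pencil is a hypothesis, since Donaldson's construction only gives pencils of large degree. I do not obtain a volume bound for $17\le b_2\le 20$, nor any bound on $b_3$, and the optimal constant may well be $64$.

Part (2) is deduced from a statement in algebraic geometry. We write $T_S$ for the twist along a spherical object $S$.

\begin{thm}\label{thm:triple}
Let $Y$ be the central fibre of a projective Kulikov degeneration of K3 surfaces of type III. Let $S_1,\dots,S_m\in\Perf Y$ be spherical objects with
\begin{equation}\label{eq:relation}
T_{S_1}\cdots T_{S_m}\cong[2].
\end{equation}
Suppose that, in the cohomology of a nearby fibre, the class of a point is a rational combination of the classes $\ch(S_i)$. Then $Y$ has at most $72$ triple points.
\end{thm}

The relation \eqref{eq:relation} makes $Y$ a member of a pencil of categories. Near $Y$ we show that this pencil is a smoothing of $Y$ by twisted K3 surfaces. The difficulty is that nothing is known about its other singular members. They need not be varieties, so there is no compact threefold to which one could apply Hodge theory. Section \ref{sec:degree} gets around this with a decomposition of the diagonal that uses only the smooth members.

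Several ideas come from earlier work. Noncommutative anticanonical pencils are due to Seidel \cite{SeII,SeVI,SeVIII}; see also \cite{KKP}. We build the one we need directly from \eqref{eq:relation}. Golyshev \cite{Go} saw that the classification of Fano threefolds of Picard rank one should be mirrored by extremal modular families of K3 surfaces. Hacking and Keating \cite{HK} prove the mirror equivalence that we use, and they also use point objects to exclude noncommutative deformations. Lemma \ref{lem:lift} is a case of the semiregularity principle \cite{Pri}, and the use of the diagonal goes back to Ellingsrud, Str{\o}mme and Beauville \cite{Be}.

\section{Basic facts on K3 pencils and their mirrors}\label{sec:facts}

In this section we collect the results that we quote and derive \eqref{eq:relation}. Categories are $\C$-linear, dg or $A_\infty$. Functors and natural transformations are bimodules and maps of bimodules.

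\subsection{Vanishing cycles}

Let $M$ be the Liouville domain obtained from $D$ by removing a neighbourhood of $B$. Let $L_1,\dots,L_m\subset M$ be a distinguished basis of vanishing cycles. Let $V\subset H^2(D;\Z)$ be the primitive sublattice that they span rationally. We use three standard facts.
\begin{enumerate}
\item[(F1)] Restriction identifies $H^2(X;\Q)$ with $V_\Q^\perp$ \cite{La}.
\item[(F2)] The product $\tau_{L_1}\cdots\tau_{L_m}$ is the boundary twist of $M$. As the pencil is anticanonical, it takes each closed exact graded Lagrangian $L$ to $L[2]$, up to Hamiltonian isotopy \cite{Se15,SeII}.
\item[(F3)] In the Fukaya category of $M$ we have $\tau_{L_i}(L)\cong T_{L_i}(L)$ \cite{Se03,Se08}.
\end{enumerate}

\subsection{Type III surfaces}

Let $\CY\to\Delta$ be a Kulikov degeneration of type III over a disc. Its total space is smooth with trivial canonical bundle. Its central fibre $Y=\bigcup Y_i$ is a normal crossing union of rational surfaces, with $H^1(\CO_Y)=0$. The dual complex of $Y$ is a triangulated sphere, so the number $t(Y)$ of triple points is even. By \cite{FS}, the logarithm of the monodromy on $H^2$ of a nearby fibre is
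\begin{equation}\label{eq:N}
N(x)=(x\cdot e)\,\nu-(x\cdot\nu)\,e,\qquad e^2=e\cdot\nu=0,\qquad \nu^2=t(Y).
\end{equation}
Here $e$ is the class of a vanishing torus lying in a small ball about a triple point.

\begin{thm}[Hacking--Keating \cite{HK}]\label{thm:HK}
There is a projective type III surface $Y$ with $t(Y)=B\cdot B$, and an equivalence between the derived Fukaya category of closed Lagrangians in $M$ and $\Perf Y$. Every line bundle corresponds to a Lagrangian sphere. Every component $Y_i$ contains a smooth point $p_i$ of $Y$ such that $\CO_{p_i}$ corresponds to a Lagrangian torus. Moreover $Y$ is the central fibre of a Kulikov degeneration over which all its line bundles extend.
\end{thm}

\begin{prop}\label{prop:relation}
Let $L_1,\dots,L_m$ be Lagrangian spheres satisfying {\rm(F2)}, and let $S_1,\dots,S_m$ be their mirrors. Then \eqref{eq:relation} holds as an isomorphism of functors.
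\end{prop}

\begin{proof}
The functor $\Psi=T_{S_1}\cdots T_{S_m}[-2]$ is given by a kernel on $Y\times Y$ and is an autoequivalence of $D^b\mathrm{Coh}\,Y$. By (F2) and (F3) it fixes the mirror of every closed Lagrangian brane, and hence every line bundle.

For $y\in Y$ and any line bundle $\CL$, the space $\Ext^*(\CL,\Psi\CO_y)$ is thus one-dimensional and lies in degree $0$. Taking $\CL$ very negative shows that $\Psi\CO_y$ is a sheaf of length one. So the kernel is a line bundle on the graph of an automorphism $g$ of $Y$. That line bundle is trivial because $\Psi\CO_Y\cong\CO_Y$.

Varying the local system on the torus mirror to $\CO_{p_i}$ gives a versal deformation of $\CO_{p_i}$, all of whose members are fixed by $\Psi$. Hence $g$ is the identity near each $p_i$, and so everywhere.
\end{proof}

\section{The Hodge index theorem}\label{sec:index}

In this section we prove part (1) of Theorem \ref{thm:main} and draw a consequence for $V$. Let $H\in H^2(D;\Z)$ be the primitive class of which $[B]$ is a positive multiple.

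\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By (F1) it suffices to rule out a nonzero class $u\in H^2(X;\R)$ whose restriction to $D$ satisfies $u\cdot H=0$ and $u^2\ge0$. The bound $b_2\le20$ then follows since $H^2(D)$ has signature $(3,19)$.

Blowing up $B$ gives a Lefschetz fibration over $S^2$ whose first Chern class is dual to a fibre. Its relative canonical bundle is therefore pulled back from a bundle of degree one. Take a double cover $\Sigma\to S^2$ branched at the critical values, and at one more point if $m$ is odd. The pullback fibration has ordinary double points. A small resolution is a smooth fibre bundle $\pi:Z\to\Sigma$ with vertical canonical bundle $\pi^*\eta$, where $\deg\eta=2$.

The pullback of $\omega$ is symplectic on the fibres away from the exceptional curves. Over a disc around each critical value, choose a closed form that is K\"ahler near the exceptional curve. Multiply it by a small cutoff function on the base and add it to $\omega$. This gives fibrewise symplectic forms $\omega_b$, whose classes are as close to $[\omega]$ as we wish.

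Choose compatible metrics on the fibres, and let $H^+\to\Sigma$ be the rank three bundle of self-dual harmonic forms. Consider the families Seiberg--Witten invariant $SW_1\in H^2(\Sigma)$ of the canonical spin$^c$ structure. It is the pushforward of the Chern class of the tautological line bundle on the moduli space.

In the chamber of $\omega_b$, Taubes' theorem \cite{Ta} gives exactly one solution on each fibre, and it is regular. Its spinor has nowhere vanishing component in the trivial summand of $S^+$. The tautological bundle is thus trivial, and $SW_1=0$.

For the chamber of $-\omega_b$, apply the same theorem to the symplectic forms $-\omega_b$. Their canonical spin$^c$ structure differs from ours by $\pi^*\eta$. Hence $SW_1=\pm c_1(\eta)$ in this chamber.

The Dirac index has complex rank two. So the wall crossing formula \cite{LL,BK} says that the two invariants differ by the Euler class of $H^+/\R\omega_b$, up to sign. That Euler class is therefore nonzero.

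If $u$ existed, then $u$ and $[\omega]$ would span a positive semidefinite plane in $H^2$ of every fibre. Such a plane projects injectively to $H^+$. The projection of $[\omega]$ is homotopic to $\omega_b$ through nowhere vanishing sections, so the Euler class would vanish. This is a contradiction.
\end{proof}

Thus $V$ has signature $(2,20-b_2(X))$.

\begin{lem}\label{lem:torus}
Suppose $b_2(X)\le16$, and let $L_{\rm pt}\subset M$ be the torus mirror to $\CO_{p_1}$. Then there is a Liouville automorphism $\phi$ of the completion of $M$ such that $[L_{\rm pt}]$ is a rational combination of the classes $[\phi L_i]$ in $H^2(D;\Q)$.
\end{lem}

\begin{proof}
Choose $h\in H^2(D;\Z)$ with $h\cdot H=1$. The lattice $V\cap h^\perp$ has rank at least five and is not definite. By Meyer's theorem it contains a primitive isotropic vector $v$.

If $v\equiv aH$ modulo a prime $p$, then pairing with $h$ gives $a\equiv0$, which contradicts primitivity. So $v$ and $H$ span a primitive sublattice. Hence some vector of $H^\perp$ has product $1$ with $v$.

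The class $[L_{\rm pt}]\in H^\perp$ is also isotropic. It has product $\pm1$ with the sphere mirror to $\CO_Y$. Since $H^\perp$ contains two orthogonal hyperbolic planes, Eichler's criterion \cite{GHS} gives an element of $\widetilde O^+(H^\perp)$ that takes $v$ to $[L_{\rm pt}]$.

The space of K3 surfaces with a smooth curve of class $[B]$ dominates the moduli space of polarized K3 surfaces, with connected general fibre. By the Torelli theorem its monodromy group is all of $\widetilde O^+(H^\perp)$. Symplectic parallel transport gives $\phi$.
\end{proof}

\section{The pencil of categories}\label{sec:pencil}

In Sections \ref{sec:pencil}--\ref{sec:degree} we work under the hypotheses of Theorem \ref{thm:triple}. The Hochschild cohomology $HH^j(Y)$ vanishes for $j<0$ and is $\C$ for $j=0$. It also vanishes for $j=1$, as we check in the Appendix.

\subsection{Two natural transformations}

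Let $\CA$ be the directed subalgebra on $S_1,\dots,S_m$, and put $\CD=\Perf\CA$. This category is smooth and proper, with a full exceptional collection $G_1,\dots,G_m$. There is a functor $F:\CD\to\Perf Y$ with $FG_i=S_i$. Its right adjoint $R$ takes $D^b\mathrm{Coh}\,Y$ to $\CD$.

Let $P$ be the Serre functor of $\CD$ shifted by $[-3]$. The cone of $FR\to\id$ is the product of the twists \cite{Se08}. By Serre duality on $Y$, the cone of $\id\to RF$ is $P[1]$ \cite{SeII}. So \eqref{eq:relation} gives exact triangles
\begin{gather}
FR\longrightarrow\id\stackrel{s}{\longrightarrow}[2],\label{eq:t1}\\
P\stackrel{\rho}{\longrightarrow}\id\longrightarrow RF.\label{eq:t2}
\end{gather}
Comparing the two resulting splittings of $FRF$ shows that $FP\cong F$.

For a perfect complex $G$, the map $s^j:G\to G[2j]$ vanishes for large $j$, and its cone is built from the $S_i$. Hence the $S_i$ split-generate $\Perf Y$.

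If $y$ is a singular point, then $FR\CO_y$ is perfect and $\CO_y$ is not. Therefore
\begin{equation}\label{eq:sy}
s_y\ne0\ \text{ in }\Ext^2(\CO_y,\CO_y)\quad\text{for every singular point }y.
\end{equation}

\begin{lem}\label{lem:sigma}
\begin{enumerate}
\item $\Hom^j(F,F)$ vanishes for $j<0$ and for $j=1$, and is $\C$ for $j=0$.
\item $\Hom^j(P^a,\id)=0$ for all $a\ge0$, when $j<0$ or $j=1$.
\item There is $\sigma:P\to\id$ such that $F\sigma$ is an isomorphism. It satisfies $P\sigma=\sigma P$.
\end{enumerate}
\end{lem}

\begin{proof}
Adjunction and \eqref{eq:t1} give an exact sequence
\[
HH^{j-2}(Y)\xrightarrow{s}HH^j(Y)\to\Hom^j(F,F)\to HH^{j-1}(Y)\xrightarrow{s}HH^{j+1}(Y).
\]
As $s\neq0$ by \eqref{eq:sy}, this proves (1).

Put $h^j_a=\Hom^j(P^a,\id)$. From \eqref{eq:t2} and $FP\cong F$ we get exact sequences
\[
h^j_{a-1}\xrightarrow{\rho}h^j_a\to\Hom^j(F,F)\to h^{j+1}_{a-1}.
\]
The group $h^j_{-1}$ is dual to a Hochschild homology group of the directed algebra $\CA$, and vanishes unless $j=3$. Now (2) follows by induction on $a$. Since $h^1_0=0$, the map $h_1^0\to\Hom^0(F,F)$ is onto. This gives $\sigma$.

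For $x,y:P\to\id$ the interchange law reads $x\circ Py=y\circ xP$. By (1), composition with $\rho$ is injective on $\Hom(P^2,P)$. So $\rho\circ P\rho=\rho\circ\rho P$ gives $P\rho=\rho P$. Then
\[
\rho\circ P\sigma=\sigma\circ\rho P=\sigma\circ P\rho=\rho\circ\sigma P,
\]
and hence $P\sigma=\sigma P$.
\end{proof}

\subsection{Inverting $\sigma$}

We will use the following remark several times.

\begin{lem}\label{lem:module}
Let $\CC$ be linear over a commutative ring $k_1$, and let $k_2$ be a commutative $k_1$-algebra. Let $G$ be a $\CC$-module with $\Ext^{<0}(G,G)=0$. Then lifts of $G$ to a module over $\CC\otimes_{k_1}k_2$ correspond bijectively to $k_1$-algebra maps $k_2\to\Hom(G,G)$.
\end{lem}

\begin{proof}
A lift is a map of dg algebras $k_2\to R\Hom(G,G)$. Such a map factors uniquely through the truncation $\tau_{\le0}R\Hom(G,G)=\Hom(G,G)$.
\end{proof}

Let $\CW$ be the split-closed quotient of $\CD$ by the cones of $\sigma$. Its modules are the $\CA$-modules on which $\sigma$ is invertible. Since $P\sigma=\sigma P$, we have
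\[
R\Hom_\CW(G,G')=\colim_a R\Hom_\CD(P^aG,G'),
\]
with transition maps $\sigma$. As $\CA$ is smooth, $HH^j(\CW)=\colim_a h^j_a$, which vanishes for $j<0$. So the element $f=\rho\sigma^{-1}\in HH^0(\CW)$ makes $\CW$ linear over $\C[f]$. Write $\CW_t$ for its split-closed fibre at $f=t$.

\begin{prop}\label{prop:W}
The morphism complexes of $\CW$ are perfect over $\C[f]$, and $F$ induces an equivalence $\CW_0\cong\Perf Y$.
\end{prop}

\begin{proof}
Filter the colimit by $a$. After the first step the graded pieces are cones of $\sigma$, and they are finite-dimensional. Now $\sigma$ is invertible on the cone $RF$ of $\rho$, so the square formed by $\rho$ and $\sigma$ is homotopy cartesian. Hence $f$ maps each of these cones isomorphically to the next one. The first page of the spectral sequence is thus finitely generated over $\C[f]$, and so is its limit.

The functor $F$ inverts $\sigma$ and kills $f$. By Lemmas \ref{lem:sigma}(1) and \ref{lem:module} it factors through $\CW_0$.

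As an $\CA$-bimodule, $\CW_0$ is the cone of $f$. This is the colimit of the cones of $\rho$, which is $RF$. The functor $\CW_0\to\Perf Y$ therefore induces an endomorphism of $RF$ that is compatible with the unit $\id\to RF$. By \eqref{eq:t2} it differs from the identity by an element of $\Hom^{-1}(P,RF)=0$. So the functor is fully faithful. It is an equivalence because the $S_i$ split-generate.
\end{proof}

\section{Deformations of point objects}\label{sec:points}

In this section we show that $\CW_t$ is a twisted K3 surface for small $t\ne0$.

\subsection{Points are unobstructed}

\begin{lem}\label{lem:span}
For every smooth point $y$, the class $\ch(\CO_y)\in H^{ev}(Y;\Q)$ lies in the span of the $\ch(S_i)$.
\end{lem}

\begin{proof}
Let $i:Y\to\CY'$ be the inclusion into the given projective degeneration. By hypothesis, the claim holds modulo the kernel of restriction to a nearby fibre. By the Clemens--Schmid sequence \cite{Mo}, this kernel is spanned by the classes $i^*i_*[Z]$, where $Z$ is a component of $Y$ or a curve in $Y$. It is therefore spanned by the classes $\ch(i^*i_*\CO_Z)$.

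Let $s'\in HH^2(Y)$ be the Kodaira--Spencer class of $\CY'$. The fibre of $s':\CO_Z\to\CO_Z[2]$ is $i^*i_*\CO_Z$ \cite{HT}, which is perfect since $\CY'$ is smooth. The fibre of $s:\CO_Z\to\CO_Z[2]$ is $FR\CO_Z$, which is also perfect.

Perfectness is an open condition and $Y$ is proper. So the fibres of $(1-z)s+zs'$ form a perfect family over a Zariski open subset of the $z$-line that contains $0$ and $1$. Hence $\ch(i^*i_*\CO_Z)=\ch(FR\CO_Z)$. Finally, $FR\CO_Z$ is an iterated cone of shifts of the $S_i$.
\end{proof}

Put $A_j=\C[f]/(f^j)$ and $\CC_j=\CW\otimes_{\C[f]}A_j$.

\begin{lem}\label{lem:lift}
For every smooth point $y$, the sheaf $\CO_y$ lifts to a compatible system of perfect modules over the $\CC_j$.
\end{lem}

\begin{proof}
Let $G$ be a lift over $\CC_j$. The obstruction to lifting one step further is a class $\ob(G)\in\Ext^2(\CO_y,\CO_y)$. The Serre trace is an isomorphism from this group to $\C$, so we must show that $\tr\ob(G)=0$.

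Serre duality identifies the diagonal bimodule of $\CC_1$ with its linear dual shifted by $[-2]$. Since $HH^1(Y)=0$, this isomorphism lifts to $\CC_{j+1}$. It gives a trace $\theta$ of degree $-2$ on the Hochschild complex of $\CC_{j+1}$ over $A_{j+1}$.

The obstructions to making $\theta$ equivariant for the circle action lie in negative Hochschild cohomology, which vanishes. So $\theta$ extends to a $u$-linear functional on the periodic cyclic complex that preserves the $u$-adic filtration. Here $u$ has degree $2$. For degree reasons $\theta$ vanishes on $HC^-_0$.

Let $\nabla$ be Getzler's connection \cite{Ge,Sh}. It has a simple pole in $u$, and its polar part is cap product with the Kodaira--Spencer class $\kappa$ of the family. The commutator
\[
\theta'=\partial_f\circ\theta-\theta\circ\nabla
\]
is linear in $f$, so it defines a functional on $HP_0(\CC_j/A_j)$.

Let $G'$ be any perfect $\CC_j$-module. Its Chern character lies in $HC_0^-$, so only the polar part of $\nabla$ contributes to $\theta'(\ch G')$. Up to sign and a power of $u$, the result is $\tr(\kappa_{G'})$. Differentiating the module equations of $G'$ with respect to $f$ gives $\kappa_{G'}=\pm jf^{j-1}\ob(G')$. Thus
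\[
u\,\theta'(\ch G')=\pm\, j f^{j-1}\tr\ob(G')\quad\text{in }A_j.
\]

Chern characters are horizontal for $\nabla$. A horizontal class is determined by its reduction in $HP_0(\CC_1)=H^{ev}(Y;\C)$ \cite{We}. By Lemma \ref{lem:span}, $\ch G$ is therefore a linear combination of the classes $\ch G_i$, where we regard the $G_i$ as objects of $\CC_j$. These lift to all orders. Hence $\theta'(\ch G)=0$, and so $\tr\ob(G)=0$.
\end{proof}

\subsection{The moduli space}

Consider the objects $E\in\CD$ such that $\Ext^{<0}(E,E)=0$, $\Hom(E,E)=\C$, and $\sigma_E$ is invertible. They are parametrized by an algebraic space $\CM$, locally of finite type, which carries a twisted universal family $\CE$ \cite{TV}. The element $f$ acts on $\CE$ by a function $f:\CM\to\A^1$. For $y\in Y$ put $E_y=R\CO_y$.

\begin{prop}\label{prop:moduli}
The map $y\mapsto E_y$ embeds $Y$ as an open subspace of $f^{-1}(0)$. There is an analytic neighbourhood $\CY$ of $Y$ in $\CM$ such that $f:\CY\to\Delta$ is a Kulikov degeneration with central fibre $Y$. Its smooth fibres $Y_t$ are projective.
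\end{prop}

\begin{proof}
By adjunction, $\Ext^*(E_y,E_{y'})=\Ext^*(FR\CO_y,\CO_{y'})$. By \eqref{eq:t1} this vanishes for $y\ne y'$. For $y=y'$ we find that $E_y\in\CM$, and that there is an exact sequence
\[
0\to T_yY\to\Ext^1(E_y,E_y)\to\C\xrightarrow{s_y}\Ext^2(\CO_y,\CO_y).
\]
The space $T_yY$ has dimension two at smooth points and three at singular points. By \eqref{eq:sy}, the tangent space of $\CM$ has dimension at most three at every point of $Y$.

By Lemma \ref{lem:module} and Proposition \ref{prop:W}, a deformation of $E_y$ over an Artin ring on which $f=0$ is the same as a deformation of $\CO_y$ on $Y$. This is the same as a deformation of the point $y$. So $Y\to f^{-1}(0)$ is \'etale and injective, hence an open embedding.

By Lemma \ref{lem:lift}, every smooth point of $Y$ lies in the closure of $\{f\ne0\}$. So each component of $Y$ lies in a component of $\CM$ of dimension at least three. Together with the bound on tangent spaces, this shows that $\CM$ is smooth of dimension three along $Y$.

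The locus in $\CM\times\CM$ where $\Hom(E,E')\ne0$ is closed. The diagonal is open in it, because a morphism that specializes to an isomorphism is an isomorphism nearby. The locus meets $Y\times Y$ only in the diagonal. So the compact set $Y$ has a neighbourhood in which distinct points have no morphisms between them. The diagonal of that neighbourhood is closed, so the neighbourhood is Hausdorff.

After shrinking, $f$ is proper over a disc with central fibre $Y$. Since $\omega_Y\cong\CO_Y$ and $H^1(\CO_Y)=0$, this is a Kulikov degeneration. The surfaces $Y_t$ are compact open subsets of algebraic spaces, so they are Moishezon and hence projective.
\end{proof}

Let $\alpha$ be the Brauer class by which $\CE$ is twisted. It is torsion on $\CY$, because it is restricted from the smooth locus of $\CM$.

\begin{prop}\label{prop:equiv}
For small $t\neq0$ there is an equivalence $\CW_t\cong\Perf(Y_t,\alpha)$.
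\end{prop}

\begin{proof}
The formula $\Xi(G)=R\mathcal Hom(G,\CE)^\vee$ defines a functor from $\CW$ to twisted perfect complexes on $\CY$. By Lemma \ref{lem:module} it is $\C[f]$-linear. On the central fibre it is the equivalence of Proposition \ref{prop:W}.

The maps that $\Xi$ induces on morphisms between the $G_i$ are maps of perfect complexes over $\Delta$. They are quasi-isomorphisms at $0$, and hence nearby. So $\Xi_t$ is fully faithful for small $t$.

Let $F_t:\CD\to\Perf(Y_t,\alpha)$ be the induced functor, with right adjoint $R_t$. Let $\Psi_t[2]$ be the cone of $F_tR_t\to\id$. The kernels of the $\Psi_t$ form a family whose member at $t=0$ is the structure sheaf of the diagonal. For small $t$ the kernel is therefore a sheaf that is finite and flat over the source, and so $\Psi_t$ is exact.

For any $G$, the natural map $G\to\Psi_t^jG[2j]$ now vanishes for large $j$. Its cone is built from the image of $F_t$. So this image split-generates.
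\end{proof}

\section{The degree of the Hodge bundle}\label{sec:degree}

By a \emph{K3 variation} we mean a polarized variation of Hodge structure $\T$ of weight two, over a Zariski open subset of $\P^1$, with the following properties. Its fibre is an even lattice $T$ of signature $(2,\rk T-2)$ and rank at most $21$, it has $h^{2,0}=1$, and a very general fibre contains no nonzero Hodge class.

Let $\lambda=F^2\T$. On a finite cover with unipotent local monodromies, $\lambda$ has a canonical extension. We write $\deg\lambda$ for its degree divided by the degree of the cover.

For a twisted K3 surface, the transcendental lattice is the kernel of the Brauer class on the usual transcendental lattice. A derived equivalence induces a Hodge isometry of these lattices, given by the rational Chern character of its kernel \cite{HS}.

\begin{prop}\label{prop:degree}
There is a K3 variation $\T$ with $\deg\lambda\le1$ whose monodromy logarithm at $0$ has the form \eqref{eq:N}, with $0\neq e\in T$ and $\nu\in T_\Q$.
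\end{prop}

\begin{proof}
\emph{Step 1: construction.} The data $\CA,\rho,\sigma$ are defined over a countable algebraically closed field $k_0\subset\C$. For $t\notin k_0$, the category $\CW_t$ is isomorphic to the geometric generic fibre of $\CW$, via an isomorphism of fields. By Proposition \ref{prop:equiv} that generic fibre is a twisted K3 surface.

The equivalence is given by a twisted perfect complex of $\CA$-modules on the surface, so it spreads out. We obtain a Zariski open set $C_0\subset\A^1$, an \'etale Galois cover $C\to C_0$ with group $\Gamma$, a smooth projective family of K3 surfaces $\mathcal Z\to C$, and an $\CO(C)$-linear equivalence
\[
\CW\otimes_{\C[f]}\CO(C)\cong\Perf(\mathcal Z,\beta).
\]
Let $\T_C$ be the variation whose very general fibres are the twisted transcendental lattices.

Each $\gamma\in\Gamma$ acts on the left-hand side, and hence on the right-hand side. The action is given by a twisted kernel $K_\gamma$ on the fibre product $\mathcal Z\times_{C,\gamma}\mathcal Z$. These kernels induce Hodge isometries $\gamma^*\T_C\cong\T_C$ that compose correctly. So $\T_C$ descends to a K3 variation $\T$ on $C_0$.

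\emph{Step 2: monodromy.} Over the punctured disc, the surfaces $(Y_t,\alpha)$ define a second variation $\T'$ in the same way. Its monodromy logarithm is \eqref{eq:N}. The classes $e$ and $\nu$ span the image of $N$, so they are transcendental. The torus representing $e$ lies in a ball in $\CY$, so $\alpha(e)=0$. Thus $e$ belongs to the lattice of $\T'$.

The fibres of $\T$ and $\T'$ are Hodge isometric for all but countably many small $t$. On the universal cover of the punctured disc there are only countably many isometries between the two lattices. One of them is a Hodge isometry at uncountably many points, and hence at all points.

Under this identification the two monodromies differ by an isometry that preserves every period line. Such isometries form a finite group, which both monodromies normalize. So the monodromies have a common power, and their logarithms agree.

\emph{Step 3: the diagonal.} Since $\CA$ is directed, its diagonal bimodule is an iterated cone of exterior products of perfect modules. The same holds for its localization $\CW$, regarded as a category over $\C$.

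Pull this diagonal back along $C\times C\to\A^1\times\A^1$. The result is $\bigoplus_\gamma i_{\gamma*}K_\gamma$, where $i_\gamma$ is the inclusion of $\mathcal Z\times_{C,\gamma}\mathcal Z$ into $\mathcal Z\times\mathcal Z$. Consequently
\[
\sum_\gamma\ch(i_{\gamma*}K_\gamma)\in H^{ev}(\mathcal Z;\Q)\otimes H^{ev}(\mathcal Z;\Q).
\]
This class pairs to zero with $a\boxtimes b$ for all $a,b\in H^3_c(\mathcal Z;\C)$.

By the Leray spectral sequence, $H^3_c(\mathcal Z;\C)$ contains $H^1_c(C,\T_C\otimes\C)$. Take $a$ and $b$ in this subspace. The normal bundle of $i_\gamma$ is pulled back from an affine curve, so its Todd class is $1$. By Grothendieck--Riemann--Roch, the term indexed by $\gamma$ contributes $\int\ch_2(K_\gamma)\,a\,b$. This depends only on the fibrewise action of $K_\gamma$, and equals $\langle\gamma a,b\rangle$ up to a sign that does not depend on $\gamma$.

If $a$ is $\Gamma$-invariant, we conclude that $|\Gamma|\langle a,b\rangle=0$. So the intersection form on $H^1_c(C_0,\T\otimes\C)$ vanishes identically. Let $j:C_0\to\P^1$ be the inclusion. The group $H^1(\P^1,j_*\T\otimes\C)$ is a quotient of this one on which the form is nondegenerate. It is therefore zero.

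\emph{Step 4: the degree.} By Zucker's theorem \cite{Zu}, the $(3,0)$-part of $H^1(\P^1,j_*\T\otimes\C)$ consists of the square integrable holomorphic one-forms with values in $\lambda$. So there are no nonzero such forms.

Extend $\lambda$ to a line bundle $\bar\lambda$ on $\P^1$ whose generator at each puncture has norm $|z|^c$, up to logarithms, with $-1<c\le0$. Then $\deg\bar\lambda\ge\deg\lambda$. All sections of $\bar\lambda\otimes K_{\P^1}$ are square integrable. So this bundle has no nonzero sections, and $\deg\lambda\le\deg\bar\lambda\le1$.
\end{proof}

\section{Cusps and modular forms}\label{sec:cusps}

In this section we bound the size of a cusp in terms of the degree of the Hodge bundle. We write $U$ for the hyperbolic plane, and root lattices are negative definite.

\begin{thm}\label{thm:cusp}
Let $\T$ be a K3 variation. Suppose that at some puncture $N(x)=(x\cdot e)\nu-(x\cdot\nu)e$, where $0\ne e\in T$, $\nu\in T_\Q$, $e^2=e\cdot\nu=0$ and $\nu^2>0$. Then $\nu^2<74\,(\deg\lambda)^2$.
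\end{thm}

\subsection{Orders of vanishing}

Suppose that $T$ is embedded, not necessarily primitively, in an even unimodular lattice $L$ of signature $(2,n)$. On a finite cover, the local monodromies are unipotent and the monodromy extends to $L$, acting trivially on $T^\perp$. A modular form of weight $w$ on the period domain of $T$, holomorphic at the cusps, then gives a section of the canonical extension of $\lambda^w$.

Write $e=ae_0$, with $e_0$ primitive in $L$ and $a\ge1$. In the tube domain coordinate $z$ attached to $e_0$, the monodromy is translation by $a\nu$. We choose signs so that $\nu$ lies in the positive cone. By the nilpotent orbit theorem \cite{Sc},
\[
z(t)=\frac{\log t}{2\pi i}\,a\nu+(\text{holomorphic in }t).
\]
The period vector normalized by $\Omega\cdot e_0=1$ generates the canonical extension of $\lambda$.

Suppose that the form is not identically zero on our curve. Suppose also that every exponent $\mu$ in its Fourier expansion at $e_0$ lies in the positive cone and satisfies $\mu^2\ge y$. Then $\mu\cdot a\nu\ge\sqrt{y\,\nu^2}$ by the reverse Cauchy--Schwarz inequality. Summing orders of vanishing over the points above the puncture gives
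\begin{equation}\label{eq:order}
\nu^2\le\frac{w^2}{y}\,(\deg\lambda)^2 .
\end{equation}

Now take $L=II_{2,26}$. Let $\CR$ be the root system of $T^\perp$. Let $x(\CR)$ be its number of positive roots, and let $y(\CR)$ be the squared length of its Weyl vector.

\begin{lem}\label{lem:borcherds}
If $\CR\neq\emptyset$, then \eqref{eq:order} holds with $w=12+x(\CR)$ and $y=y(\CR)$.
\end{lem}

\begin{proof}
Borcherds \cite{Bo} constructed a holomorphic modular form $\Phi$ of weight $12$ for $L$. It vanishes simply on the hyperplanes orthogonal to roots, and nowhere else. Divide $\Phi$ by the linear forms of the positive roots of $\CR$, and restrict to the period domain of $T$. The result $\Phi_T$ is modular of weight $12+x(\CR)$ \cite{BKPS}. Its zeros lie on rational hyperplanes, so it does not vanish identically on our curve.

Up to a nonzero constant, $\Phi_T$ is the restriction of $\bigl(\prod_{\delta>0}\partial_\delta\bigr)\Phi$, where $\delta$ runs over the positive roots of $\CR$. At any zero-dimensional cusp, the exponents $\mu\in II_{1,25}$ of $\Phi$ lie in the closed positive cone. The differential operator kills a term unless $\mu\cdot\delta\ne0$ for every $\delta\in\CR$.

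For a surviving term, the projection of $\mu$ to the span of $\CR$ is a regular integral weight. Its length is thus at least that of the Weyl vector. Since $\mu^2\ge0$ and $T^\perp$ is negative definite, the projection of $\mu$ away from $T^\perp$ lies in the positive cone and has square at least $y(\CR)$. These projections are the exponents of $\Phi_T$. The same computation shows that $\Phi_T$ is holomorphic at all cusps.
\end{proof}

\subsection{Choice of the embedding}

Let $\CR_0$ be a root lattice with $\rk T+\rk\CR_0\le25$. Then $T\oplus\CR_0$ embeds in $II_{2,26}$. Indeed, it embeds rationally by the Hasse--Minkowski theorem, because the codimension is at least three. It then lies in a maximal even lattice of $II_{2,26}\otimes\Q$. All such lattices are unimodular, and hence isomorphic to $II_{2,26}$.

An irreducible root system of rank $r$ and Coxeter number $h$ has $x=rh/2$ and $y=rh(h+1)/12$. So
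\begin{equation}\label{eq:root}
\frac{x^2}{y}=\frac{3rh}{h+1}<3r .
\end{equation}
For a decomposition $\CR=\CR_1\oplus\CR_2\oplus\cdots$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
Q:=\frac{(12+x(\CR))^2}{y(\CR)}\le\frac{(12+x(\CR_1))^2}{y(\CR_1)}+\sum_{i\ge2}\frac{x(\CR_i)^2}{y(\CR_i)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Since $e\cdot\nu=0$ and $\nu^2>0$, the rank of $T$ is at least three. There are four cases.

\emph{Case 1: $T$ embeds in $U\oplus U$.} This includes all $T$ of rank three: then $T_\Q\cong U_\Q\oplus\langle2d\rangle$, and we pass to a maximal even lattice as above. The period domain of $U\oplus U$ is a product of two half planes. The product of the discriminant cusp forms in the two variables has weight $12$ and no zeros. Its exponents are the pairs $(a_1,a_2)\in U$ with $a_1,a_2\ge1$, and these have square $2a_1a_2\ge2$. So \eqref{eq:order} holds with $w^2/y=72$.

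In the remaining cases we use Lemma \ref{lem:borcherds} and show that $Q<74$. Recall that $x(E_8)=120$ and $y(E_8)=620$, and that a sublattice $E_8$ is always an orthogonal summand.

\emph{Case 2: $\rk T=4$, and $T$ does not embed in $U\oplus U$.} Take $\CR_0=E_8^2$. Then $\CR=E_8^2\oplus\CR'$ with $\rk\CR'\le8$. We have $\CR'\ne E_8$, since the complement of $E_8^3$ is $U\oplus U$. So all components of $\CR'$ have $h\le18$. By \eqref{eq:root} and \eqref{eq:CS},
\[
Q\le\frac{252^2}{1240}+24\cdot\frac{18}{19}<51.22+22.74<74 .
\]

\emph{Case 3: $5\le\rk T\le17$.} Take $\CR_0=E_8$. Then $\CR=E_8\oplus\CR'$ with $\rk\CR'\le15$, and
\[
Q\le\frac{132^2}{620}+45<74 .
\]

\emph{Case 4: $18\le\rk T\le21$.} Take $\CR_0=D_4$. Now $\rk\CR\le10$. The component $\CR_1$ containing $D_4$ is one of $D_4,\dots,D_{10},E_6,E_7,E_8$. Among these, $(12+x)^2/y$ is largest for $D_4$, where it equals $576/14<42$. Hence $Q<42+18<74$.
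\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:triple}]
Apply Theorem \ref{thm:cusp} to the variation of Proposition \ref{prop:degree}. This gives $t(Y)=\nu^2<74$. Since $t(Y)$ is even, $t(Y)\le72$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $Y$ be as in Theorem \ref{thm:HK}, and let $\phi$ be as in Lemma \ref{lem:torus}. The spheres $\phi L_i$ again satisfy (F2). By Proposition \ref{prop:relation} their mirrors $S_i$ satisfy \eqref{eq:relation}.

Write $[L_{\rm pt}]=\sum a_i[\phi L_i]$, and put $c=\ch(\CO_{p_1})-\sum a_i\ch(S_i)$. Line bundles are mirror to Lagrangian spheres, and Euler characteristics of Floer cohomology are intersection numbers. So $\chi(\CL,c)=0$ for every line bundle $\CL$ on $Y$.

Consider the degeneration of Theorem \ref{thm:HK}. It is projective, because an ample line bundle extends. On a nearby fibre, $c$ lies in
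\[
H^0\oplus(\text{image of }\operatorname{Pic}Y)_\Q\oplus H^4 .
\]
This space is spanned by the Chern characters of the line bundles $\CL$. Its middle summand consists of algebraic classes and contains an ample one, so the Mukai pairing on the space is nondegenerate. Therefore $c$ restricts to zero.

Theorem \ref{thm:triple} now applies, and gives $c_1(X)^3=B\cdot B=t(Y)\le72$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:index}]
We have $0<r^3H^3\le72$. So $r\le4$, and $H^3=1$ if $r=4$. The number $rH^3$ is the square of $H|_D$, and so it is even. For $r=3$ this forces $H^3=2$.
\end{proof}

\section{Appendix}

\subsection{Vanishing of $HH^1(Y)$}

Let $Y$ be the central fibre of a projective Kulikov degeneration $\CY'\to\Delta$ of type III. Since $H^1(\CO_Y)=0$, the local-to-global spectral sequence reduces the vanishing of $HH^1(Y)$ to that of $H^0(T_Y)$. Here $T_Y$ is the sheaf of derivations.

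Put $\Theta=T_{\CY'}(-\log Y)|_Y$. A computation in the local model $xyz=0$ gives an exact sequence
\[
0\to\bigoplus_iK_{Y_i}\to\Theta\to T_Y\to0 .
\]
The $Y_i$ are rational, so $H^0(K_{Y_i})=H^1(K_{Y_i})=0$. Hence $H^0(T_Y)=H^0(\Theta)$.

Next consider the sequence
\[
0\to T_{\CY'/\Delta}(-\log Y)|_Y\to\Theta\to\CO_Y\to0 .
\]
The canonical bundle is trivial, so the first sheaf is isomorphic to the sheaf of relative logarithmic one-forms. It has no sections, because logarithmic Hodge numbers are constant in the family \cite{St}.

The connecting map sends $1\in H^0(\CO_Y)$ to the logarithmic Kodaira--Spencer class. Cup product with this class is the map induced by $N$ on the graded pieces of the limit Hodge filtration. That map is nonzero in type III. So the connecting map is injective, and $H^0(\Theta)=0$.

\begin{thebibliography}{99}
\bibitem{BK} D. Baraglia, H. Konno, \emph{On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds}, arXiv:1903.01649.
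\bibitem{Be} A. Beauville, \emph{Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels}, in Geometry and analysis (Bombay, 1992), Tata Institute, 1995.
\bibitem{Bo} R. Borcherds, \emph{Automorphic forms on $O_{s+2,2}(\R)$ and infinite products}, Invent. Math. 120 (1995).
\bibitem{BKPS} R. Borcherds, L. Katzarkov, T. Pantev, N. Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998).
\bibitem{FP10} J. Fine, D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010).
\bibitem{FP15} J. Fine, D. Panov, \emph{Circle-invariant fat bundles and symplectic Fano 6-manifolds}, J. London Math. Soc. 91 (2015).
\bibitem{FS} R. Friedman, F. Scattone, \emph{Type III degenerations of K3 surfaces}, Invent. Math. 83 (1986).
\bibitem{Ge} E. Getzler, \emph{Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).
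\bibitem{Go} V. Golyshev, \emph{Classification problems and mirror duality}, in Surveys in geometry and number theory, LMS Lecture Notes 338, 2007.
\bibitem{GHS} V. Gritsenko, K. Hulek, G. Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).
\bibitem{HK} P. Hacking, A. Keating, \emph{Homological mirror symmetry for projective K3 surfaces}, arXiv:2503.05680.
\bibitem{HS} D. Huybrechts, P. Stellari, \emph{Equivalences of twisted K3 surfaces}, Math. Ann. 332 (2005).
\bibitem{HT} D. Huybrechts, R. Thomas, \emph{$\P$-objects and autoequivalences of derived categories}, Math. Res. Lett. 13 (2006).
\bibitem{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Bogomolov--Tian--Todorov theorems for Landau--Ginzburg models}, J. Differential Geom. 105 (2017).
\bibitem{KSZ} P. Konstantis, S. Sabatini, L. Zoller, \emph{Finiteness and boundedness of positive monotone Hamiltonian GKM$_3$ spaces}, arXiv:2606.28768.
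\bibitem{La} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology 20 (1981).
\bibitem{LL} T.-J. Li, A.-K. Liu, \emph{Family Seiberg--Witten invariants and wall crossing formulas}, arXiv:math/0107211.
\bibitem{LP} N. Lindsay, D. Panov, \emph{$S^1$-invariant symplectic hypersurfaces in dimension 6 and the Fano condition}, J. Topol. 12 (2019).
\bibitem{Mo} D. Morrison, \emph{The Clemens--Schmid exact sequence and applications}, Ann. of Math. Stud. 106, 1984.
\bibitem{Oh} Y.-G. Oh, \emph{Seidel's long exact sequence on Calabi--Yau manifolds}, Kyoto J. Math. 51 (2011).
\bibitem{OO} H. Ohta, K. Ono, \emph{Notes on symplectic 4-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996).
\bibitem{Pri} J. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).
\bibitem{Pr} Yu. Prokhorov, \emph{On the degree of Fano threefolds with canonical Gorenstein singularities}, Sb. Math. 196 (2005).
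\bibitem{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{Se03} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).
\bibitem{Se08} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.
\bibitem{Se15} P. Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{SeII} P. Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. II}, arXiv:1404.1352.
\bibitem{SeVI} P. Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. VI}, arXiv:1810.07119.
\bibitem{SeVIII} P. Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. VIII}, arXiv:2106.00803.
\bibitem{Sh} N. Sheridan, \emph{Formulae in noncommutative Hodge theory}, J. Homotopy Relat. Struct. 15 (2020).
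\bibitem{St} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).
\bibitem{Ta} C. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).
\bibitem{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem{We} C. Weibel, \emph{The Hodge filtration and cyclic homology}, $K$-Theory 12 (1997).
\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients}, Ann. of Math. 109 (1979).
\end{thebibliography}

\end{document}
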